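\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Os}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\H}{\mathrm H}

\begin{document}
\title[Weak approximation without rational connectedness]{Weak approximation without rational connectedness\\ via pointed elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective model over $\Q$ of the moduli space $M_{1,11}$ of elliptic curves with ten further marked points. We prove that $X$ satisfies weak approximation over every number field. Since Ramanujan's $\Delta$ defines a non-zero global $11$-form on $X$, weak approximation over all finite extensions implies neither rational connectedness nor the vanishing of $\H^i(X,\Os_X)$ for all $i>0$. This answers two questions of Wittenberg in the negative, and shows that the theorem of Ambrosi, Newton and Pagano on $2$-forms does not extend to forms of arbitrary degree. The proof studies the dynamics, over each local field, of the group generated by $\GL_{10}(\Z)$ and one non-linear birational involution.
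\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A smooth variety $V$ over a number field $L$ satisfies weak approximation if $V(L)$ is dense in $\prod_{v\in S}V(L_v)$ for every finite set $S$ of places. In this paper we show that a variety which is not even uniruled can have this property over all number fields at once.

\subsection{Weak approximation over all finite extensions}
\subsubsection{Main result}
Let $V$ be a smooth projective variety over a number field which satisfies the Hasse principle and weak approximation over all finite extensions. In 2010 Wittenberg asked the following questions, which are recorded in \cite[after Question 1.4]{BN}.
\begin{itemize}
\item[(W1)] Is $V$ geometrically rationally connected?
\item[(W2)] Is $\H^i(V,\Os_V)=0$ for all $i>0$?
\item[(W3)] Is $\H^2(V,\Os_V)=0$?
\end{itemize}
The vanishing of $\H^1(V,\Os_V)$ follows from work of Harari \cite{Har}. Bright and Newton \cite{BN} answered (W3) positively in the presence of a prime of good ordinary reduction, and Ambrosi, Newton and Pagano \cite{ANP} did so in general. We settle the two remaining questions.

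\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety over $\Q$ birational to $M_{1,11}$. For every number field $L$ and every finite set $S$ of places of $L$, the set $X(L)$ is dense in $\prod_{v\in S}X(L_v)$.
\end{theorem}

\subsubsection{Applications}
The variety $X$ has rational points, and it has a non-zero global $11$-form (Lemma \ref{lem:basic}). This gives the following.

\begin{corollary}\label{cor:witt}
The answer to {\rm(W1)} and {\rm(W2)} is no. There is a smooth projective $\Q$-variety $X$ with $\H^{11}(X,\Os_X)\neq0$, hence not uniruled, which satisfies the Hasse principle and weak approximation over every number field.
\end{corollary}

By \cite[\S1.1]{ANP}, a non-zero $2$-form makes almost every place relevant to an obstruction to weak approximation over some finite extension. For the $11$-form of $X$, no place is relevant over any extension. Theorem \ref{thm:main} also has a concrete form.

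\begin{corollary}\label{cor:curves}
Let $L$ be a number field and $S$ a finite set of places. For $v\in S$, choose an elliptic curve $y^2=x^3+a_vx+b_v$ over $L_v$ and ten affine $L_v$-points on it. Then there are an elliptic curve $y^2=x^3+ax+b$ over $L$ and ten $\Z$-linearly independent $L$-points on it whose coefficients and coordinates are arbitrarily close to the given ones at every $v\in S$.
\end{corollary}

\subsubsection{Comparison with previous results}
The space $M_{1,n}$ is rational for $n\le10$ \cite{Bel}, so weak approximation is immediate in that range. The space $M_{1,11}$ has Kodaira dimension zero \cite[Theorem 3]{BF}, so no parametrisation is available.

Propagating rational points along elliptic fibrations is a classical method for proving Zariski density, see \cite{BT}. The closest earlier results on local density concern K3 surfaces over $\Q$ and one prime at a time. Swinnerton-Dyer \cite{SD} proved $2$-adic density for some diagonal quartics, using two elliptic fibrations. Pannekoek \cite{Pan} and Konstantinou, Navone and Spencer \cite{KNS} proved $p$-adic density for Kummer surfaces. By \cite{ANP}, no K3 surface can satisfy the conclusion of Theorem \ref{thm:main}.

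Several ideas used below come from elsewhere. That $E(\Q_p)$ has few topological generators is exploited in \cite{Pan}, and we use the analogous fact for finite fields. Alternating between the fibre translations of different fibrations is the method of \cite{BGS} for the Markoff surface and of \cite{CD} in real and complex dynamics. The linear birational automorphisms of $M_{1,n}$ and the divisors $D_a$ below appear in \cite{CC}, and the threefolds of Section \ref{sec:pencils} are those of Schoen \cite{Sch}.

\begin{remark}
Our proof is specific to $M_{1,11}$. It does not decide whether a non-zero $i$-form with $3\le i\le 10$ is compatible with weak approximation over all finite extensions.
\end{remark}

\subsection{Strategy}
\subsubsection{From one place to several}
The group $\GL_{10}(\Z)$ acts birationally on $X$ by taking linear combinations of the marked points. We construct a second fibration of $X$, in genus one curves, along which the underlying elliptic curve varies. Inversion in its fibres is a birational involution $\sigma$. We let $\Gamma$ be the group generated by $\GL_{10}(\Z)$ and $\sigma$. It contains a translation $\tau$ along the new fibration. Our rational points are the $\Gamma$-translates of the points of a rational divisor $D\subset X$.

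Let $K$ be a local field. On a certain open part $H$ of a divisor, the fibres degenerate and $\tau$ acts on them by a multiplier of absolute value different from $1$. Suitable large powers of $\tau$ are close to the identity near a smooth fibre, but move points a long way near $H$. This allows us to move at one place without disturbing the others. We call a closed set \emph{stable} if it is closed under the resulting limits (Definition \ref{def:stable}). Theorem \ref{thm:main} then follows from two local statements.

\begin{theorem}\label{thm:stable}
A stable set which contains the generic $K$-points of $D$ contains $\Gamma H$.
\end{theorem}

\begin{theorem}\label{thm:dense}
For every local field $K$ of characteristic zero, $\Gamma H$ is dense in $X(K)$.
\end{theorem}

\subsubsection{Strategy for the proof of Theorem \ref{thm:dense}}
The difficulty is that $[K:\Q_p]$ is unbounded, so $E(K)$ can need arbitrarily many topological generators. Linear combinations of ten points then reach very little. They do, however, usually suffice to make three of the points small compared with two others. In that region a word in $\Gamma$ enlarges discs by a definite factor (Section \ref{sec:expansion}), and repeating this makes any open set meet $H$. The only obstacle to entering the region is a configuration with many independent points on a cuspidal reduction. We remove it by one non-linear move, which makes the reduction semistable (Section \ref{sec:admissible}).

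\subsection{Organisation of the paper}
Section \ref{sec:geometry} constructs $\Gamma$ and $H$. Section \ref{sec:stable} proves Theorem \ref{thm:stable}. Sections \ref{sec:expansion} and \ref{sec:admissible} contain the analysis at a finite place. Section \ref{sec:proofs} deduces Theorem \ref{thm:dense} and the main results.

\subsection{Conventions}
Local fields have characteristic zero and may be archimedean. If $K$ is non-archimedean, we write $\Os$, $\pi$, $k$, $p$ and $v$ for its ring of integers, a uniformiser, its residue field, the residue characteristic and the valuation. A bar denotes reduction modulo $\pi$. A $K$-point of an integral $\Q$-variety is \emph{generic} if it lies over the generic point. By Baire's theorem, generic points are dense in the $K$-points of a smooth geometrically integral variety. For a finite abelian group $A$, we write $d(A)$ for its minimal number of generators. We use freely the theory of N\'eron models and Tate curves \cite[Chapters IV and V]{Sil}, and the birational invariance of weak approximation \cite[Proposition 13.2.3]{CTS}.

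\section{Birational symmetries of the moduli space}\label{sec:geometry}
We fix a model of $M_{1,11}$ in Section \ref{sec:model}, construct the second fibration in Section \ref{sec:pencils}, and define $H$ in Section \ref{sec:hyp}.

\subsection{The variety $X$}\label{sec:model}
Let $\Lambda$ be the free abelian group with basis
\[
c_1,\ c_2,\ b_1,\dots,b_6,\ m_1,\ m_2 .
\]
Let $X^\circ$ be the moduli space over $\Q$ of pairs $(E,\phi)$ without non-trivial automorphisms, where $E$ is an elliptic curve and $\phi:\Lambda\to E$ is a homomorphism. It is a smooth quasi-projective variety of dimension $11$ which contains $M_{1,11}$ as a dense open subset, and $\GL(\Lambda)$ acts on it. We may assume that $X$ is a smooth projective compactification of $X^\circ$. We often write $a$ for $\phi(a)$.

For primitive $a\in\Lambda$, let $D_a\subset X^\circ$ be the divisor $\phi(a)=0$. It is smooth and geometrically integral, and so is $D_a\cap D_b$ if $(a,b)$ extends to a basis. We put $D=D_{m_1}$.

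\begin{lemma}\label{lem:basic}
The variety $X_{\mathbb C}$ has a regular $11$-form which vanishes nowhere on $X^\circ$. The divisors $D_a$ are rational over $\Q$.
\end{lemma}
\begin{proof}
Uniformise $E$ as $\mathbb C/(\Z+\Z w)$, with marked points $z_1,\dots,z_{10}$. The form $\Delta(w)\,dw\wedge dz_1\wedge\dots\wedge dz_{10}$ descends to $X^\circ$ because $\Delta$ has weight $12$, and it has no zeros there. It is square-integrable because $\Delta$ is a cusp form, so it extends to $X$.

The divisor $D_a$ parametrises elliptic curves with nine points. Nine general points $q_1,\dots,q_9\in\PP^2$ lie on a unique cubic. Take $q_9$ as origin, and mark $q_1,\dots,q_8$ and the class of $\Os(1)(-3q_9)$. This identifies $D_a$ birationally with $(\PP^2)^9/\mathrm{PGL}_3$, hence with $(\PP^2)^5$.
\end{proof}

Let $\mathcal D$ be the set of prime divisors of $X$ along which some regular $11$-form does not vanish. It contains the closures of the $D_a$.

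\begin{lemma}\label{lem:divisors}
Let $\gamma:X\dashrightarrow X'$ be a birational map to a smooth projective variety. Then $\gamma$ is a local isomorphism at the generic point of each member of $\mathcal D$. If $X'=X$, then $\gamma$ permutes $\mathcal D$.
\end{lemma}
\begin{proof}
The map $\gamma$ is defined at that generic point, and $\gamma^*$ is bijective on regular $11$-forms. So some $\gamma^*\omega$ does not vanish there. Hence $\gamma$ is \'etale there, so a local isomorphism, and $\omega$ does not vanish along the image.
\end{proof}

For a local field $K$, let $\Omega=\Omega(K)\subset X(K)$ be the set of generic $K$-points of $X$ and of the members of $\mathcal D$. It is dense in $X(K)$, and $\Omega\cap D_a(K)$ is dense in $D_a(K)$. By Lemma \ref{lem:divisors}, the birational automorphisms of $X$ are local isomorphisms at every point of $\Omega$, and they act on $\Omega$ by homeomorphisms.

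\subsection{The second fibration}\label{sec:pencils}
Let $(E,\phi)$ be a pair with $c_1\ne c_2$ in $E$. Let $x,y:E\to\PP^1$ be maps of degree two with zero divisors $[0]+[c_1]$ and $[0]+[c_2]$. They embed $E$ in $\PP^1\times\PP^1$ as a curve of bidegree $(2,2)$. Put
\[
b_0=0,\qquad b_7=2c_1+2c_2-b_1-\dots-b_6 .
\]
The divisor $[b_0]+\dots+[b_7]$ is cut out on $E$ by a $(2,2)$-form. Together with the equation of $E$, this form spans a pencil with base points $b_0,\dots,b_7$.

Conversely, a pencil with eight distinct numbered base points, a smooth member, and two points $m_1,m_2$ on that member determine a pair. The origin is $b_0$, and $c_1,c_2$ are the residual intersections with the two rulings through $b_0$. The two constructions are mutually inverse where the base points are distinct. Thus $X$ is birationally fibred over the moduli space of pencils. The fibres are the threefolds $\Sigma\times_{\PP^1}\Sigma$, where $\Sigma$ is the rational elliptic surface of the pencil.

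When $b_0$ is a simple base point, the pencil has a basis of the form
\begin{equation}\label{eq:FG}
F=x+f'x^2+fy^2+xy(\cdots),\qquad G=y+gx^2+g'y^2+xy(\cdots).
\end{equation}
We write $E_T$ for the member $F=TG$. If $f=0$ then $F$ vanishes on the line $x=0$, so $[0]+[c_1]$ lies in the base scheme. Hence $f\ne0$ for a general pencil, and likewise $g\neq 0$.

Now fix the pencil and the two coordinates $s_1=x(m_1)$ and $s_2=y(m_2)$. The remaining data vary in the curve $C=C_1\times_{\PP^1}C_2$, where
\[
C_1=\{(y,T):F(s_1,y)=TG(s_1,y)\},\qquad C_2=\{(x,T):F(x,s_2)=TG(x,s_2)\}.
\]
Each $C_i$ is a double cover of the $T$-line. For small $s_1,s_2$ their branch points are near $0$ and near $\infty$ respectively, so the generic curve $C$ is smooth of genus one. It has a rational point $o$, given by
\[
m_1=m_2=(s_1,s_2),
\]
which we take as origin. Let $\sigma$ be inversion on $C$, viewed as a birational involution of $X$ over $\Q$. The covering involutions $\iota_i:m_i\mapsto c_i-m_i$ lie in $\GL(\Lambda)$. They have rational quotients, so they act on $C$ as $P\mapsto\iota_i(o)-P$. We put
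\[
\Gamma=\langle\GL(\Lambda),\sigma\rangle,\qquad \tau=\iota_1\sigma .
\]
Thus $\tau$ is translation by $\iota_1(o)$.

\subsection{Hyperbolic points}\label{sec:hyp}
At a generic $K$-point of $D_{m_2}$ we have $s_2=0$. Then $C_2$ is the union of the two sections $m_2=0$ and $m_2=c_2$, which cross over $T=\infty$. The surface obtained by varying $s_2$ is smooth there. So $C$ is a fibre of type $I_2$, made of two copies of $C_1$ glued at the zeros of $G(s_1,y)$. The points $o$ and $\iota_1(o)$ lie on the copy $m_2=c_2$. Hence $\tau$ is translation by an element $u$ of the identity component, which is a torus. As a scalar, $u$ is defined up to inversion.

\begin{definition}
Let $H$ be the set of generic $K$-points of $D_{m_2}$ with $|u|\neq1$.
\end{definition}

At a point of $H$ the torus is split, since a non-split one-dimensional torus is compact. The involution $\sigma$ fixes the pencil and $s_1,s_2$, and preserves both components of $C$. Hence $\sigma H=H$.

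\begin{lemma}\label{lem:H}
\begin{enumerate}
\item There are a dense open $W\subset D_{m_1}\cap D_{m_2}$ and a neighbourhood $V$ of $W(K)$ in $D_{m_2}(K)$ such that $V\cap\Omega\subset H$.
\item Suppose that $K$ is non-archimedean, that $F,G$ are integral, and that $f,g$ are units. Then a generic point of $D_{m_2}$ with $|s_1|<1$ lies in $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the binary quadratics $A=F(s_1,y)$ and $B=G(s_1,y)$. The nodes are the zeros of $B$, the point $o$ is $y=0$, and $\iota_1$ is the involution attached to $A/B$. We have
\[
u+u^{-1}-2=\frac{\operatorname{disc}(B)\,(A'B-AB')(0)^2}{\operatorname{Res}(A,B)\,B(0)^2}.
\]
Indeed, by invariance it is enough to check this for $A=w^2+\kappa$ and $B=w$, with $o$ at $w=w_0$, where $u=\kappa/w_0^2$. By \eqref{eq:FG}, the right side is
\[
\frac{(1+O(s_1))(-s_1+O(s_1^2))^2}{(fs_1+O(s_1^2))\,g^2s_1^4}=\frac{1+O(s_1)}{fg^2s_1^3}.
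\]
The error terms on the left are polynomials over $\Z$ in $s_1$ and the coefficients of $F,G$. This proves (2). It also proves (1), since $s_1=0$ on $D_{m_1}$.
\end{proof}

\section{Stable sets}\label{sec:stable}
In this section $K$ is any local field. Section \ref{sec:limits} shows how limits under $\tau$ pass from one divisor to another. Section \ref{sec:proofstable} deduces Theorem \ref{thm:stable}.

\subsection{Limits of translations}\label{sec:limits}
\begin{definition}\label{def:stable}
A closed subset $Y\subset\Omega$ is \emph{stable} if the following holds for every $\Gamma$-conjugate $\rho$ of $\tau$. If $y_N\in Y$ for all large integers $N$, and $\rho^Ny_N\to y\in\Omega$, then $y\in Y$.

A pair $(a,b)$ which extends to a basis of $\Lambda$ is \emph{good} for $Y$ if there are a dense open $W\subset D_a\cap D_b$ and a neighbourhood $V$ of $W(K)$ in $D_a(K)$ with $V\cap\Omega\subset Y$.
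\end{definition}

The group $\Gamma$ permutes the stable sets. Put $\beta=m_1+b_1-c_2$ and $\beta'=m_2-c_2$.

\begin{lemma}\label{lem:limit}
If $Y$ is stable and $(\beta,\beta')$ is good for $Y$, then $H\subset Y$.
\end{lemma}
\begin{proof}
Let $z\in H$. Fix its pencil and $s_1$, and let $s=s_2$ vary near $0$. This gives a family $C_s$ with a split fibre of type $I_2$ at $s=0$. Choose an analytic section $z(s)$ through $z$. It passes through the non-identity component.

Define a second section $\delta(s)$ as follows. Put $m_1=(s_1,y(b_1))$, which determines $T$, and let $m_2$ be the point of $E_T$ near $c_2$ with $y=s$. Then $m_1=c_2-b_1$, so $\delta(s)\in D_\beta$. The point $\delta(0)$ lies on the identity component. It is a generic point of $D_\beta\cap D_{\beta'}$, because the pencil and $s_1$ are generic. Hence $\delta(s)$ lies in the neighbourhood $V$ for small $s$.

Near $s=0$, Tate uniformisation gives $C_s(K)=K^\times/q(s)^\Z$, with $q(s)=s^2q_0(s)$. In this description $\tau$ is multiplication by $u(s)$, the section $\delta(s)$ is $\zeta(s)$, and $z(s)$ is $s\,\xi(s)$. Here $q_0,u,\zeta,\xi$ are analytic and non-zero at $0$. The equation $\tau^N\delta(s)=z(s)$ is implied by
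\[
s=u(s)^N\frac{\zeta(s)}{\xi(s)},\qquad\text{and also by}\qquad s=u(s)^{-N}\frac{\xi(s)}{\zeta(s)q_0(s)} .
\]
Use the first equation if $|u(0)|<1$ and the second if $|u(0)|>1$. For all large $N$, the right side is a contraction of a fixed small disc. Its fixed point $s_N$ is non-zero and tends to $0$. So $\tau^N\delta(s_N)\to z$.

The map $\tau^N$ is regular at $\delta(s_N)$. We can therefore choose $y_N\in V\cap\Omega$ so close to $\delta(s_N)$ that $\tau^Ny_N\to z$. By stability, $z\in Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}\label{sec:proofstable}
Let $Y$ be stable. By Lemmas \ref{lem:limit} and \ref{lem:H}(1), if $(\beta,\beta')$ is good then so is $(m_2,m_1)$. These four vectors extend to a basis. Applying $\GL(\Lambda)$, we see that if $(a,b,a',b')$ extends to a basis and $(a,b)$ is good, then $(a',b')$ is good.

So if a basis contains one good pair, then all pairs from that basis are good. An elementary operation changes only one basis vector, so it preserves this property. Hence, if one pair is good, all pairs are. Lemma \ref{lem:limit} then gives $\gamma H\subset Y$ for all $\gamma\in\GL(\Lambda)$. This applies in particular if $Y\supset\Omega\cap D(K)$ or if $Y\supset H$.

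Consider the set of $\gamma\in\Gamma$ such that every stable set containing $H$ contains $\gamma H$. It is closed under products, since $\Gamma$ permutes the stable sets. We have just seen that it contains $\GL(\Lambda)$, and it contains $\sigma$ because $\sigma H=H$. So it is all of $\Gamma$, and the theorem follows.\qed

\section{Expansion at a finite place}\label{sec:expansion}
In this section and the next, $K$ is non-archimedean. We define admissible pairs in Section \ref{sec:adm}, construct an expanding map near them in Section \ref{sec:shear}, and prove in Section \ref{sec:discs} that they lie in the closure of $\Gamma H$.

\subsection{Admissible pairs}\label{sec:adm}
\subsubsection{The filtration}
Let $(E,\phi)$ be a generic $K$-point of $X$, so that $\phi$ is injective. Let $\mathcal E_0$ be a minimal Weierstrass model. For $n\ge1$, let $\mathcal E_n$ be the model obtained by multiplying each coefficient $a_i$ by $\pi^{ni}$. It has cuspidal reduction. Let $E^{(n)}\subset E(K)$ be the subgroup of points with smooth reduction on $\mathcal E_n$. Then $E^{(n+1)}$ is the subgroup of points reducing to zero on $\mathcal E_n$. Put
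\[
\Lambda_n=\phi^{-1}(E^{(n)}),\qquad A_n=\Lambda/\Lambda_n,\qquad B_n=\Lambda_n/\Lambda_{n+1}.
\]
The groups $A_n$ and $B_n$ are finite, and infinitely many $B_n$ are non-zero. The group $A_0$ embeds in the component group, so $d(A_0)\le2$. The group $B_n$ embeds in the additive group of $k$ if $\mathcal E_n$ has cuspidal reduction, and otherwise $d(B_n)\le2$.

\subsubsection{Integral embeddings}\label{sec:integral}
Suppose that $a_1,a_2\in E^{(n)}$ have distinct reductions on $\mathcal E_n$. The bundles $\Os([0]+[a_i])$ embed $\mathcal E_n$ in $(\PP^1\times\PP^1)_{\Os}$ as a relative $(2,2)$-curve. Indeed, on the special fibre they are base-point-free and not isomorphic. So the image is an integral $(2,2)$-curve and the map onto it is birational. Both curves have arithmetic genus one, so it is an isomorphism.

A pencil containing $E$ then has an integral basis, consisting of the equation of $\mathcal E_n$ and a form whose reduction is non-zero on the special fibre. Since that fibre is integral, the zeros of this reduction on it are the reductions of the base points, with the same multiplicities at smooth points.

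\subsubsection{The definition}
Put $\alpha=c_1+c_2-b_1-b_2$.

\begin{definition}\label{def:adm}
A generic pair $(E,\phi)$ is \emph{admissible} if there are integers $0\le n\le n'$ such that:
\begin{itemize}
\item[(A1)] $c_2\in\Lambda_n\setminus\Lambda_{n+1}$, $c_1\in\Lambda_{n'}\setminus\Lambda_{n'+1}$, and $c_1\not\equiv c_2$ modulo $\Lambda_{n+1}$;
\item[(A2)] none of $b_1,\dots,b_7$ is congruent to $0$, $c_1$ or $c_2$ modulo $\Lambda_{n+1}$;
\item[(A3)] $\alpha,m_1,m_2\in\Lambda_{n'+1}$.
\end{itemize}
\end{definition}

Fix an admissible pair for the rest of this section, and put $\theta=|\pi|^{n'-n}\le1$. Embed $\mathcal E_n$ using $c_1,c_2$, and write $\bar E$ for its special fibre. By (A2), the origin is a simple base point modulo $\pi$. So $F,G$ in \eqref{eq:FG} form an integral basis of the pencil.

\begin{lemma}\label{lem:coords}
The coefficients $f,g$ are units, and $E=E_{T_1}$ with $|T_1|=\theta$. For $T$ in the residue disc of $T_1$, let $a$ be the $y$-coordinate of $\alpha\in E_T$. Then
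\[
T=T_0+\lambda_1a+\lambda_2a^2+\cdots\in\Os[[a]],\qquad\text{with }\lambda_1\in\Os^\times\text{ and }|T_0|=\theta .
\]
\end{lemma}
\begin{proof}
If $f$ were not a unit, $\bar F$ would vanish on the line $x=0$. It would then not be the equation of $\bar E$, and the base scheme would contain $[0]+[\bar c_1]$. This contradicts (A2). The same argument applies to $g$.

Since $\bar c_2\ne0$, the curve $\bar E$ is not tangent to $y=0$ at the origin, so $T_1\in\Os$. If $n'=n$, it is not tangent to $x=0$ either, so $T_1$ is a unit. If $n'>n$, then $y$ is a parameter of the formal group and $|y(c_1)|=\theta$. As $y(c_1)=T_1/(f-g'T_1)$, we again get $|T_1|=\theta$.

Let $L$ be the $(1,1)$-curve through $0,b_1,b_2$. Its fourth intersection with $E_T$ is $\alpha$. By (A2) and (A3), $\bar L$ meets $\bar E$ with multiplicity exactly $2$ at the origin. It is not the curve $xy=0$, since it contains $\bar b_1$. So it is smooth at the origin and tangent to $\bar E$, and $L$ has an integral equation $x-T_0y+\eta xy$ with $T_0\equiv T_1$. Restricting $F/G$ to $L$ gives the power series in the statement, and the multiplicity $2$ shows that $\lambda_1$ is a unit. Finally $|T_1-T_0|<\theta$ by (A3), so $|T_0|=\theta$.
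\end{proof}

We now work in the threefold $\Sigma\times_{\PP^1}\Sigma$ of this pencil. Near $m_1=m_2=0$ we use the coordinates $T$, $y_1=y(m_1)$ and $y_2=y(m_2)$. Our pair lies in the polydisc
\[
\mathcal R=\{(a,y_1,y_2)\in K^3:\ |a|,|y_1|,|y_2|<\theta\},
\]
on which $|T|=\theta$. The formal group law of $E_T$ in the parameter $y$ has coefficients in $\Os[[a]]$. Hence $\mathcal R$ is preserved by the \emph{linear moves}, by which we mean $\GL_2(\Z)$ acting on $(m_1,m_2)$ and the maps $m_i\mapsto m_i\pm\alpha$. Each is given by the corresponding linear map in $(a,y_1,y_2)$, plus integral terms of degree at least two.

\subsection{An expanding map}\label{sec:shear}
For $\epsilon\in|K^\times|$ with $\epsilon<\theta$, consider the affinoid
\[
\mathcal A_\epsilon=\{|T|=\theta,\ |y_1|=|y_2|=\epsilon\}.
\]
For functions on $\mathcal A_\epsilon$, write $P\approx Q$ if $P=Q(1+h)$ with $h$ analytic of supremum norm less than $1$. Put $\kappa=\#k^\times$.

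\begin{proposition}\label{prop:shear}
Some $\psi_\epsilon\in\Gamma$ fixes the pencil and induces an automorphism of $\mathcal A_\epsilon$ such that
\[
T\circ\psi_\epsilon\approx T\mu^\kappa .
\]
Here $\mu$ is a Laurent monomial in $T,y_1,y_2$ with coefficient in $K$, of absolute value $1$ on $\mathcal A_\epsilon$, in which the exponent of $y_1$ or of $y_2$ is prime to $p$.
\end{proposition}
\begin{proof}
\emph{Step 1: the skeleton of $C$.} Take $s_1,s_2\in\mathbb C_p^\times$ with valuations $v_1,v_2>0$, and consider the integral models of $C_1,C_2$ given by their equations. Put $y'=fy-T(1+g'y)$. The special fibre of $C_1$ consists of the two sections $y=0$ and $y'=0$. They cross only over $T=0$, where the local equation is $yy'=s_1\cdot(\text{unit})$. Similarly, the special fibre of $C_2$ consists of two sections, one of which is $x=0$. They cross over $T=\infty$ in a node of thickness $v_2$.

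The fibre product is thus a semistable model of $C$ whose special fibre is a cycle of four lines, with nodes of thickness $v_1,v_2,v_1,v_2$. So $C$ is a Tate curve, and its skeleton is a circle of length $2(v_1+v_2)$, see \cite[Chapter 4]{Ber}. Let
\[
\lambda:C(\mathbb C_p)\to\mathbb R/2(v_1+v_2)\Z
\]
be the retraction onto the skeleton. We place the component $x=y=0$ at $0$, and orient the circle so that $\lambda=v(y')$ at its node over $T=0$. Then $\lambda-\lambda(o)$ is a group homomorphism, being the valuation of the Tate parameter up to sign.

If $-v_2/2<\lambda(P)<v_1/2$, then $\lambda(P)=v(T(P))$. Each $T$ with valuation in this range comes from exactly one such point $P$. It is obtained by taking the root of smaller absolute value in each of the equations of $C_1$ and $C_2$.

The point $o$ has $y=s_2$ and $x=s_1$. If $v_1>v_2$, it reduces to the above node with $v(y')=v_1-v_2$. If $v_1=v_2$, it reduces to a smooth point of the component $x=y=0$. The case $v_1<v_2$ is symmetric. So $\lambda(o)=v_1-v_2$ in all cases. The involution $\iota_i$ exchanges the two components of $C_i$. Therefore $\iota_1,\iota_2,\sigma$ act on the skeleton by
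\[
\lambda\mapsto v_1-\lambda,\qquad \lambda\mapsto-v_2-\lambda,\qquad \lambda\mapsto2(v_1-v_2)-\lambda .
\]
In particular, $\iota_1\iota_2$ and $\tau$ shift $\lambda$ by $v_1+v_2$ and by $2v_2-v_1$. So for each $(i,j)\in3\Z^2$ there is a word in these two translations which shifts $\lambda$ by $iv_1+jv_2$, for all $v_1,v_2$.

\emph{Step 2: from valuations to monomials.} On $E_T$ we have $x=Ty+O(y^2)$ near the origin. So $s_1\approx Ty_1$ and $s_2=y_2$ on $\mathcal A_\epsilon$, and $T,s_1,s_2$ are also coordinates there. As $\epsilon<\theta\le1$, the affinoid $\mathcal A_\epsilon$ lies in the range $-v_2/2<\lambda<v_1/2$. So does a slightly larger open polyannulus in these coordinates.

Suppose that an analytic function over $K$ has constant absolute value $1$ on such an open polyannulus. Then it is $\approx c$ on $\mathcal A_\epsilon$, for some $c\in\Os^\times$. Indeed, each term of its Laurent series is bounded by $1$ on the open polyannulus, so each non-constant term has norm less than $1$ on $\mathcal A_\epsilon$.

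\emph{Step 3: the case $p\ne3$.} Choose coprime integers $i_0,j_0$ with $(\theta\epsilon)^{i_0}\epsilon^{j_0}=1$, and put $(i,j)=(3i_0,3j_0)$. Let $\psi$ be the corresponding word from Step 1. It fixes $s_1,s_2$, and it fixes $\lambda$ on $\mathcal A_\epsilon$, so it is an automorphism of $\mathcal A_\epsilon$. On a slightly larger polyannulus, $v(T\circ\psi)=v(T)+iv_1+jv_2$. By Step 2, $T\circ\psi\approx cTs_1^is_2^j$. Take $\psi_\epsilon=\psi^\kappa$ and $\mu=cT^iy_1^iy_2^j$.

\emph{Step 4: the case $p=3$.} On $\mathcal A_\epsilon$ we have $\lambda=v_1-v_2$, so $\sigma$ preserves $\mathcal A_\epsilon$. Put $r=y_1/y_2$. By Steps 1 and 2,
\[
T\circ\sigma\approx cs_1^2/(s_2^2T)\approx cr^2T .
\]
As $\sigma$ fixes $s_1$ and $s_2$, it follows that $r\circ\sigma\approx1/(cr)$. Let $\psi$ be $\sigma$ followed by the exchange of $m_1$ and $m_2$. Then $T\circ\psi\approx cr^2T$ and $r\circ\psi\approx cr$. Hence $T\circ\psi^\kappa\approx T(c^\kappa r^2)^\kappa$. Take $\psi_\epsilon=\psi^\kappa$ and $\mu=c^\kappa r^2$.
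\end{proof}

At $K$-points we have $\mu^\kappa\equiv1$ modulo $\pi$. So $\psi_\epsilon$ changes $T$ by less than $\theta$, and it preserves $\mathcal R\cap\mathcal A_\epsilon$.

\subsection{Enlarging discs}\label{sec:discs}
\begin{proposition}\label{prop:admdense}
Every admissible pair lies in the closure of $\Gamma H$.
\end{proposition}
\begin{proof}
Let $U$ be an open neighbourhood of the pair in $X^\circ(K)$. Let $\mathcal U$ be the smallest subset of $\mathcal R$ which contains $U\cap\mathcal R$, and which is invariant under the linear moves and under each $\psi_\epsilon$ on $\mathcal R\cap\mathcal A_\epsilon$. All these maps are local isomorphisms, so $\mathcal U$ is open.

It is enough to show that $\mathcal U$ meets $\{y_2=0\}$. Indeed, since the pencil is generic, $\mathcal U$ then contains a generic point of $D_{m_2}$. This point lies in $H$ by Lemma \ref{lem:H}(2), and it is a $\Gamma$-translate of a point of $U$.

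Suppose that $\mathcal U$ does not meet $\{y_2=0\}$. By symmetry it does not meet $\{y_1=0\}$ either. Give $K^3$ the supremum norm. A \emph{segment} with direction $\xi\in K^3\setminus\{0\}$ is a map $\delta:\Os\to\mathcal U$ such that
\[
\|\delta(t)-\delta(t')-(t-t')\xi\|<|t-t'|\,\|\xi\|\qquad\text{for all }t\ne t'.
\]
Its \emph{length} is $\|\xi\|$. It is \emph{horizontal} if $\xi=(\xi_0,0,0)$. A linear move sends a segment to a segment, and acts linearly on its direction.

Let $\epsilon<\theta$ be the largest norm of a point of $\mathcal U$. After adding $\alpha$ to $m_1$ if necessary, some point of $\mathcal U$ has $\max(|y_1|,|y_2|)=\epsilon$. So there are horizontal segments on which this equality holds. Their lengths are at most $\epsilon$, and we choose one of maximal length $\ell$.

Let $i$ be the exponent of $y_1$ in the monomial $\mu$ attached to $\psi_\epsilon$. We assume that $p\nmid i$; otherwise exchange the indices $1$ and $2$ in what follows. After swapping $m_1$ and $m_2$ if necessary, $|y_2|=\epsilon$ on the segment. Replace $m_1$ by $m_1+\alpha$ or by $m_1+\alpha+m_2$. For one of the two choices, the new segment $\delta$ has $|y_1|=\epsilon$ at $\delta(0)$. Its direction is $(\xi_0,\xi_0,0)$, with $|\xi_0|=\ell$.

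If $\ell=\epsilon$, the contraction principle gives a zero of $y_1\circ\delta$ in $\Os$, which we have excluded. So $\ell<\epsilon$, and $\delta$ lies in $\mathcal A_\epsilon$. Write $\Delta$ for the difference between values at $\delta(t)$ and at $\delta(t')$. Expanding in Laurent monomials shows that any analytic function $h$ on $\mathcal A_\epsilon$ satisfies
\begin{equation}\label{eq:lip}
|\Delta h|\le\|h\|_{\sup}\max\Bigl(\frac{|\Delta T|}{\theta},\frac{|\Delta y_1|}{\epsilon},\frac{|\Delta y_2|}{\epsilon}\Bigr)=\|h\|_{\sup}\,\frac{\ell}{\epsilon}\,|t-t'| .
\end{equation}
The maximum is attained only by the middle term. Hence, by Proposition \ref{prop:shear},
\[
\Delta(T\circ\psi_\epsilon)=\kappa i\,\frac{T}{y_1}(\delta(0))\,\xi_0\,(t-t')+\text{a term of absolute value}<\frac{\theta\ell}{\epsilon}|t-t'| .
\]
Here $\kappa i$ is a unit. On the other hand, \eqref{eq:lip} gives $|\Delta(y_j\circ\psi_\epsilon)|\le\ell|t-t'|$ for $j=1,2$. By Lemma \ref{lem:coords}, $\psi_\epsilon\circ\delta$ is therefore a horizontal segment of length $\theta\ell/\epsilon>\ell$, on which $|y_1|=|y_2|=\epsilon$. This contradicts the choice of $\ell$.
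\end{proof}

\section{Reduction to admissible pairs}\label{sec:admissible}
The aim of this section is the following statement.

\subsection{Statement}
\begin{proposition}\label{prop:reduce}
Every generic $K$-point of $X$ has an admissible $\Gamma$-translate.
\end{proposition}

In Section \ref{sec:bases} we show that a change of basis is enough, except in one situation. We treat that situation in Section \ref{sec:cusp}.

\subsection{Choosing a basis}\label{sec:bases}
Fix a generic pair $(E,\phi)$.

\begin{lemma}\label{lem:basis}
Let $n\le n'$, and let $\tilde c_1,\tilde c_2\in A_{n'+1}$ be classes which satisfy {\rm(A1)}. Let $N$ be the subgroup they generate in $A_{n+1}$, and put $Q=A_{n+1}/N$. Assume that $A_{n'+1}/\langle\tilde c_1,\tilde c_2\rangle\to Q$ is bijective, that $d(Q)\le5$, and that one of the following holds:
\begin{enumerate}
\item $|Q|\ge3$;
\item $|Q|=2$ and $|N|\ge4$;
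\item $Q=0$ and $|N|\ge7$;
\item $Q=0$, $|N|\in\{5,6\}$ and $\tilde c_2=2\tilde c_1$.
\end{enumerate}
Then the pair has an admissible $\GL(\Lambda)$-translate.
\end{lemma}
\begin{proof}
Put $e=\tilde c_1+\tilde c_2$ and $\mathcal F=\{0,\tilde c_1,\tilde c_2\}\subset A_{n+1}$. We first find $h_1,\dots,h_5\in A_{n+1}$ which generate $Q$, and such that none of
\begin{equation}\label{eq:seven}
h_1,\quad e-h_1,\quad h_2,\quad h_3,\quad h_4,\quad h_5,\quad e-h_2-h_3-h_4-h_5
\end{equation}
lies in $\mathcal F$.

In case (1) we make all seven elements non-zero in $Q$. Start with five generators of $Q$, and add a non-zero one to those which vanish. If $h_2+\dots+h_5=0$ in $Q$, replace $h_5$ by $h_5+h_l$, for some $l\le4$ with $h_l\ne-h_5$. If there is no such $l$, then $h_5$ generates $Q$, and we replace it by $h_5-h_1=2h_5\ne0$.

In case (2), take all $h_i\notin N$. Only the last element of \eqref{eq:seven} lies in $N$, and we move it out of $\mathcal F$ by adding an element of $N$ to $h_5$. In case (3), take $h_1\notin\mathcal F\cup\{e\}$ and $h_2,h_3,h_4\notin\mathcal F$. Then $h_5$ has to avoid at most six values. In case (4), identify $\tilde c_1$ with $1\in\Z/|N|$. Take $(h_i)=(4,3,3,4,4)$ if $|N|=5$, and $(h_i)=(4,3,3,3,3)$ if $|N|=6$.

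Lift the $h_i$ to $A_{n'+1}$. The tuple $(\tilde c_1,\tilde c_2,h_1,\dots,h_5,0,0,0)$ generates this group, and we claim that it lifts to a basis of $\Lambda$. Let $m$ be the exponent of $A_{n'+1}$. By Gasch\"utz's lemma \cite[Lemma 17.7.2]{FJ}, the tuple lifts to a basis of $\Lambda/m$. Rescaling the last vector makes the determinant $1$, and $\mathrm{SL}_{10}(\Z)\to\mathrm{SL}_{10}(\Z/m)$ is surjective. This proves the claim.

Call the resulting basis $(c_1,c_2,b_1,b_3,b_4,b_5,b_6,\alpha,m_1,m_2)$, and put $b_2=c_1+c_2-b_1-\alpha$. Then $b_1,\dots,b_7$ have the classes \eqref{eq:seven}, so (A1)--(A3) hold.
\end{proof}

We call a level $n$ \emph{large} if $|B_n|\ge4$ and $|A_{n+1}|\ge5$. For any $n$, with $s=d(A_n)$, Smith normal form gives a decomposition
\[
\Lambda=\Lambda'\oplus\Lambda'',\qquad \operatorname{rank}\Lambda'=s,\qquad\Lambda''\subset\Lambda_n .
\]
We write $B''$ for the image of $\Lambda''$ in $B_n$.

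\begin{lemma}\label{lem:large}
Suppose that $n$ is large, $s\le3$ and $s+d(B'')\le7$. Then the pair has an admissible $\GL(\Lambda)$-translate.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:basis} with $n'=n$. If $d(B'')\ge2$, let $\tilde c_1,\tilde c_2$ be two members of a generating set of $B''$ of minimal size. Then $N$ is not cyclic, and $d(Q)\le s+d(B'')-2\le5$.

If $d(B'')\le1$, then $d(A_{n+1})\le4$. If $B_n$ is not cyclic, choose $\tilde c_1,\tilde c_2\in B_n$ generating a non-cyclic subgroup. If it is cyclic, let $\tilde c_1$ be a generator and put $\tilde c_2=2\tilde c_1$.

In all cases $|N|\ge4$. If $Q=0$ then $|N|\ge5$, and groups of order $5$ or $6$ are cyclic. So one of the conditions (1)--(4) holds.
\end{proof}

\begin{lemma}\label{lem:cases}
Either the pair has an admissible $\GL(\Lambda)$-translate, or there is a level with $s\le3$ and $d(B'')\ge8-s$.
\end{lemma}
\begin{proof}
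By Lemma \ref{lem:large}, we are done if there is a large level $m$ with $d(A_m)\le3$. Assume that there is none. Let $n$ be the least level with $B_n\ne0$ and $|A_n|\ge3$, and let $n'$ be the next level with $B_{n'}\ne0$.

We claim that $d(A_n)\le2$. If $B_m=0$ for all $m<n$, then $A_n=A_0$ and this is clear. Otherwise let $m<n$ be the last level with $B_m\ne0$. Then $|A_m|\le2$, so $m$ is not large. Hence $|A_n|=|A_{m+1}|\le6$, and the claim follows.

So $n$ is not large. As $|A_n|\ge3$, this means that $|B_n|\le3$. Then $d(A_{n'})=d(A_{n+1})\le3$, so $n'$ is not large either, and $|B_{n'}|\le3$. Let $\tilde c_2$ lift a generator of $B_n$, and let $\tilde c_1$ generate $B_{n'}$. Then $A_{n'+1}/\langle\tilde c_1,\tilde c_2\rangle=Q=A_n$, and Lemma \ref{lem:basis}(1) applies.
\end{proof}

\subsection{Leaving a cuspidal reduction}\label{sec:cusp}
\subsubsection{An invariant}
For a $(2,2)$-form $Ay^2+By+C$, write $B^2-4AC=\sum_i a_ix^i$ and put
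\[
c_4=a_2^2-3a_1a_3+12a_0a_4 .
\]
This is an invariant of degree $4$. If the curve is singular at the origin, $c_4$ is the square of the discriminant of the quadratic part. So, in any characteristic, $c_4$ vanishes on a singular curve if and only if that curve has a singularity other than a node. In characteristic $2$, the invariant $c_4$ is the fourth power of the coefficient of $xy$.

\subsubsection{A formula for a non-linear move}
Choose coordinates $(\xi,\eta)$ on $\PP^1\times\PP^1$ in which the point $(s_1,s_2)$ is $(\infty,\infty)$, and assume that it is not on $E$. Let $\Phi$ be the equation of $E$, normalised to have value $1$ at this point. Let $\Psi$ be a form of the pencil which vanishes there. Write their restrictions to the two rulings through the point as
\[
\begin{aligned}
\Phi&=(\eta-\eta_1)(\eta-\eta_1'),&\Psi&=e_1\eta+e_1'&&\text{on }\xi=\infty,\\
\Phi&=(\xi-\xi_2)(\xi-\xi_2'),&\Psi&=e_2\xi+e_2'&&\text{on }\eta=\infty .
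\end{aligned}
\]
Here $\eta_1$ and $\xi_2$ correspond to $m_1$ and $m_2$. Let $\gamma_1,\gamma_1',\gamma_2,\gamma_2'$ be the values of $\Psi$ at $\eta_1,\eta_1',\xi_2,\xi_2'$.

\begin{lemma}\label{lem:formula}
The involution $\iota_1\sigma\iota_2$ replaces $E$ by the curve $\Phi^*=M\Phi+N\Psi=0$, where
\[
\begin{aligned}
M&=(e_2^2\gamma_1-e_1^2\gamma_2)(e_1^2\gamma_2'-e_2^2\gamma_1'),\\
N&=e_1e_2\,(\gamma_1\gamma_2'-\gamma_1'\gamma_2)\bigl(e_2(\eta_1-\eta_1')-e_1(\xi_2-\xi_2')\bigr).
\end{aligned}
\]
In particular, $\Phi^*$ is homogeneous of degree $6$ in $\Psi$.
\end{lemma}
\begin{proof}
Use the coordinate $w_i=\Psi/e_i^2$ on the $i$th ruling. Put $\mu_i=\gamma_i/e_i^2$ and $\mu_i'=\gamma_i'/e_i^2$. With $t=\Phi/\Psi$, the curve $C$ is
\[
t=\frac{(w_1-\mu_1)(w_1-\mu_1')}{w_1}=\frac{(w_2-\mu_2)(w_2-\mu_2')}{w_2}.
\]
Our point is $(\mu_1,\mu_2)$, and $o=(\infty,\infty)$. The function $w_1-w_2$ has simple poles at $\iota_1(o)$ and $\iota_2(o)$, and no others. Its involution is therefore $P\mapsto\iota_1(o)+\iota_2(o)-P$, which is $\iota_1\sigma\iota_2$.

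Put $\delta=\mu_1-\mu_2$ and $\delta'=\mu_2'-\mu_1'$. The second solution of $w_1-w_2=\delta$ has $w_1=-\mu_1'\delta/\delta'$. There
\[
t=-\frac{(\mu_1\mu_2'-\mu_1'\mu_2)(\delta+\delta')}{\delta\delta'}=-\frac NM.\qedhere
\]
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:reduce}}
By Lemma \ref{lem:cases}, we may assume that some level $n$ has $s\le3$ and $d(B'')\ge8-s$. Then $\mathcal E_n$ has cuspidal special fibre $\bar E$, and $B''$ is an $\mathbb F_p$-subspace of $k$ of dimension at least $8-s\geq5$. We will reach a pair with semistable reduction for which the level $0$ is large. For such a pair $d(A_0)\le2$ and $d(B_0)\le2$, so Lemma \ref{lem:large} then finishes the proof.

\emph{Step 1: a basis.} It is convenient to take $m_2$ as origin. So we use the basis
\[
w=m_1-m_2,\qquad a_i=c_i-2m_2\quad(i=1,2),\qquad q_l=b_l-m_2\quad(0\le l\le6)
\]
of $\Lambda$, and put $q_7=2a_1+2a_2-q_0-\dots-q_6$. After translation by $-m_2$, the curve is embedded by the classes $[0]+[a_i]$, the base points are $q_0,\dots,q_7$, and the two moving points are $w$ and $0$.

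After applying an element of $\GL(\Lambda)$, we may assume the following: $w,a_1,a_2,q_0,\dots,q_{6-s}$ is a basis of $\Lambda''$, the remaining $q_l$ with $l\le6$ form a basis of $\Lambda'$, and $w,a_1,a_2$ are independent in $B''$. If $s\ge1$, the points $q_{7-s},\dots,q_7$ are non-zero in $A_n$, because $s=d(A_n)$. So they reduce to the cusp. If $s=0$, all eight base points have smooth reduction.

Embed $\mathcal E_n$ as in Section \ref{sec:integral}. The two rulings of Lemma \ref{lem:formula} meet $\bar E$ in the four distinct smooth points $\bar w$, $\bar a_1-\bar w$, $0$, $\bar a_2$. In particular, they do not cross on $\bar E$. So we may take $\xi,\eta,\Phi,\Psi$ integral, with $\bar\Psi\neq0$, and the formula for $\Phi^*$ can be reduced modulo $\pi$. The form $\bar\Psi$ is determined by its restriction to $\bar E$.

\emph{Step 2: a non-zero polynomial.} Let $z$ be a coordinate on the normalisation of $\bar E$ which identifies the smooth locus with $\mathbb G_a$ and puts the cusp at infinity. Sections of $\Os(2,2)$ on $\bar E$ pull back to polynomials of degree at most $8$, and every polynomial of degree at most $6$ occurs. Let $z_l$ be the reduction of $q_l$, whenever this is smooth. Up to a scalar,
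\[
\bar\Psi=\prod_l(z-z_l).
\]
Regard $z_0,\dots,z_{6-s}$ as variables. If $s=0$, then $z_7$ is a constant minus their sum. The products above, with their scalar multiples, are Zariski dense in a vector space $V$. This is the space of polynomials of degree at most $7-s$ if $s\ge1$, and the space of all sections if $s=0$. In both cases $V$ contains the polynomials of degree at most $4$.

We claim that $c_4(\bar\Phi^*)$ is not identically zero on $V$. The values $\gamma_1,\gamma_1',\gamma_2,\gamma_2'$ are independent linear forms on $V$, and $M,N$ depend only on them. Each factor of $N$ is non-zero, so we can choose $\bar\Psi\in V$ with $\bar N\ne0$. Let $\Psi_0$ be the product of the two rulings above and the two rulings through the cusp. It pulls back to a polynomial of degree $4$, so it lies in $V$. It defines a cycle of four lines, so $c_4(\Psi_0)\ne0$. Adding $t\Psi_0$ to $\bar\Psi$ does not change $\bar M$ or $\bar N$. Hence $c_4(\bar\Phi^*)$ becomes a polynomial in $t$ with leading coefficient $\bar N^4c_4(\Psi_0)\neq0$. This proves the claim.

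Let $c$ be $c_4$ if $p$ is odd, and the coefficient of $\xi\eta$ if $p=2$. We obtain a non-zero polynomial
\[
P(z_0,\dots,z_{6-s})=c(\bar\Phi^*)\prod_{l<l'}(z_l-z_{l'})(z_l+z_{l'}-\bar a_1),
\]
where $l,l'$ run over the base points with smooth reduction. Its degree in each variable is at most the following.
\[
\begin{array}{c|cc}
 & p=2 & p\ge3\\ \hline
s=0 & 12+56 & 48+56\\
1\le s\le3 & 6+2(6-s) & 24+2(6-s)
\end{array}
\]
Every entry is less than $p^{7-s}$.

We may add to $q_l$, for $l\le6-s$, any combination of the other basis vectors of $\Lambda''$. This makes $z_l$ run over at least $|B''|/p\ge p^{7-s}$ values, and changes none of $w,a_1,a_2$ or the other variables. Doing this for $l=0,\dots,6-s$ in turn, we arrange that $P\neq0$.

\emph{Step 3: the new pair.} Apply $\iota_1\sigma\iota_2$, and let $\mathcal E^*$ be the model $\Phi^*=0$ of the new curve. Since $c_4(\bar\Phi^*)\ne0$, its special fibre $\bar E^*$ is smooth or a cycle of rational curves. So the minimal desingularisation of $\mathcal E^*$ is the minimal regular model, and the reduction is semistable. Two consequences follow for the filtration of the new pair. Points with distinct reductions on $\bar E^*$ are distinct in $A_1$. Points reducing to smooth points of one geometric component of $\bar E^*$ are equal in $A_0$.

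As $c_4(\bar\Phi)=0$, we have $\bar N\ne0$. So $\bar E^*$ meets $\bar E$ exactly in the reduced base scheme $\bar\Psi=0$. Let $0\le l\le3$. Since $P\ne0$, the point $\bar q_l$ is a simple base point, hence a smooth point of $\bar E^*$. Moreover, no other base point reduces to the vertical ruling through $\bar q_l$. So the intersection of this ruling with $\bar E$ is not contained in the base scheme, and the ruling is not a component of $\bar E^*$. It meets $\bar E^*$ in the reductions of the points $b_l$ and $c_1-b_l$ of the new pair. Both are smooth points, because either they coincide or the intersection is transverse.

Choose a geometric component of $\bar E^*$ which is not a vertical ruling. It meets each of these four distinct rulings, in a smooth point which is the reduction of an element of $\Lambda$. Hence $|B_0|\ge4$ for the new pair. The base point $b_7$ reduces to a point on none of the four rulings, so $|A_1|\ge5$. Thus the level $0$ is large, as required.\qed

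\section{Proof of the main result}\label{sec:proofs}
We complete the local theory in Section \ref{sec:pfdense}, treat several places in Section \ref{sec:pfmain}, and deduce the corollaries in Section \ref{sec:pfcor}.

\subsection{Proof of Theorem \ref{thm:dense}}\label{sec:pfdense}
If $K$ is non-archimedean, Propositions \ref{prop:reduce} and \ref{prop:admdense} show that every generic point lies in the closure of $\Gamma H$. Generic points are dense, so we are done.

Let $K$ be archimedean, and let $U\subset X^\circ(K)$ be open and non-empty. Torsion points are dense in $E(K)$, so $U$ contains a pair with $\phi(\Lambda)$ finite. This group has two generators. Hence some $\GL(\Lambda)$-translate of $U$ meets $D_{m_1}\cap D_{m_2}$. As this variety is smooth and irreducible, the translate meets the open set $W$ of Lemma \ref{lem:H}(1). It therefore meets $H$.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}
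Let $S=\{v_1,\dots,v_r\}$. Write $X_i$, $D_i$ and $\Omega_i$ for $X(L_{v_i})$, $D(L_{v_i})$ and $\Omega(L_{v_i})$. Let $Z$ be the closure of $X(L)$ in $\prod_iX_i$. Elements of $\Gamma$ are defined over $\Q$ and are local isomorphisms at the points of each $\Omega_i$. So $Z\cap\prod_i\Omega_i$ is invariant under the diagonal action of $\Gamma$. We prove by induction on $j$ that
\begin{equation}\label{eq:induction}
X_1\times\dots\times X_j\times D_{j+1}\times\dots\times D_r\subset Z .
\end{equation}
For $j=0$ this is weak approximation for the rational variety $D$. For $j=r$ it is the theorem.

Assume \eqref{eq:induction} for $j-1$, and put
\[
Y=\bigl\{y\in\Omega_j:\ X_1\times\dots\times X_{j-1}\times\{y\}\times D_{j+1}\times\dots\times D_r\subset Z\bigr\}.
\]
This set is closed in $\Omega_j$ and contains $\Omega_j\cap D_j$. By Theorems \ref{thm:stable} and \ref{thm:dense}, it is enough to show that $Y$ is stable.

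Let $\rho=\gamma\tau\gamma^{-1}$, and let $y_N\in Y$ satisfy $\rho^Ny_N\to y\in\Omega_j$. Choose arbitrary points $z_i\in\Omega_i$ for $i<j$, and $z_i\in\Omega_i\cap D_i$ for $i>j$. We will find an infinite set of positive integers $N$, and points $z_{i,N}$ in the same sets as the $z_i$, such that $\rho^Nz_{i,N}\to z_i$ for all $i\ne j$. Applying $\rho^N$ to the point of $Z$ with coordinates $z_{i,N}$ and $y_N$ then shows that $(z_1,\dots,y,\dots,z_r)\in Z$. Since the possible $z_i$ are dense, this gives $y\in Y$.

For $i<j$, take $z_{i,N}=\rho^{-N}z_i$. For $i>j$, spread out the generic curve $C$ to an elliptic scheme $\mathcal C$ over a smooth base, on which $\tau$ is translation by a section. Let $X'$ be a smooth projective compactification of $\mathcal C$. By Lemma \ref{lem:divisors}, the members of $\mathcal D$ give distinct prime divisors of $X'$. Only finitely many of them miss $\mathcal C$, and $\tau$ permutes these. There are two cases.

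If $\gamma^{-1}D$ misses $\mathcal C$, then some positive power of $\rho$ preserves $D$. We let $N$ run over the multiples of that exponent, and again take $z_{i,N}=\rho^{-N}z_i$.

If $\gamma^{-1}D$ meets $\mathcal C$, then each $\gamma^{-1}z_i$ with $i>j$ lies on a fibre of $\mathcal C$, which is an elliptic curve over $L_{v_i}$. The product of the groups of points of these fibres is compact. So along some sequence $N\to\infty$, the $N$th multiple of the section tends to zero in all of them. We take $z_{i,N}=z_i$, and then $\rho^Nz_i\to z_i$.

Hence $Y$ is stable, which completes the induction.\qed

\subsection{Proof of the corollaries}\label{sec:pfcor}
By Lemma \ref{lem:basic}, the variety $X$ has a rational point and a non-zero global $11$-form. By Serre duality, $\H^{11}(X,\Os_X)\ne0$. So Corollary \ref{cor:witt} follows from Theorem \ref{thm:main}.

For Corollary \ref{cor:curves}, consider the smooth variety
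\[
y_i^2=x_i^3+ax_i+b\quad(1\le i\le10),\qquad 4a^3+27b^2\ne0 .
\]
It is generically a $\mathbb G_m$-torsor over $X$, so it is birational to $X\times\mathbb G_m$. Hence it satisfies weak approximation over $L$.

To make the points $P_1,\dots,P_{10}$ independent, impose open conditions at eleven further places $w_0,\dots,w_{10}$ of large residue characteristic. At $w_0$, require that $E(L_{w_0})$ have no point of order $2$. At $w_i$, for $i\geq1$, require that $P_i\notin2E(L_{w_i})$ and that $P_l\in2E(L_{w_i})$ for $l\ne i$. In any relation $\sum n_iP_i=0$, all the $n_i$ are then even, and the relation can be divided by $2$. So all the $n_i$ vanish.\qed

\end{document}
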